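# Systoles and global surfaces of section of dynamically convex Reeb flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every dynamically convex contact form on $S^3$, each periodic Reeb orbit of minimal period bounds a disk-like global surface of section. Hence the cylindrical capacity of a dynamically convex domain in $\mathbb R^4$ equals the minimal period on its boundary. Moreover, any two periodic orbits link positively, and every finite collection of periodic orbits binds an open book whose pages are global surfaces of section. No nondegeneracy is assumed.

## 1. Introduction

A contact form on $S^3$ is *dynamically convex* if every periodic Reeb orbit has Conley–Zehnder index at least $3$. A *systole* is a periodic orbit of minimal period $T_{\min}$. A *Hopf orbit* is an unknotted periodic orbit with self-linking number $-1$.

### Previous results

Hofer, Wysocki and Zehnder [HWZ3] proved that a dynamically convex form has a disk-like global surface of section. They asked whether a systole bounds one. Hryniewicz [Hr1] showed that the orbits bounding such disks are exactly the Hopf orbits.

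Abbondandolo, Edtmair and Kang [AEK] proved that every systole of a *uniformly convex* domain in $\mathbb R^4$ is a Hopf orbit. Their proof uses Clarke duality. They leave open the dynamically convex case, which is also asked in [Ed, Question 1.10]. Dynamical convexity is strictly weaker than convexity, even up to symplectomorphism [CE].

A second problem is to decide which links of periodic orbits bound global surfaces of section. Ghys [Gh] proved that all do if the flow is right-handed. Whether dynamically convex flows are right-handed is Question 1 of [HSS1]. Ghys's conclusion was known for links of Hopf orbits [HSS1] and for an orbit of minimal period (see [HSS2]). For arbitrary links it was known under quantitative pinching conditions [FH].

### New results

**Theorem A.** *Every systole of a dynamically convex contact form on $S^3$ is a Hopf orbit, and therefore bounds a disk-like global surface of section.*

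For a dynamically convex star-shaped domain in $\mathbb R^4$, the least period of a Hopf orbit equals the cylindrical capacity $c_Z$ [Ed] and the first ECH capacity [HHR]. This gives the following.

**Corollary B.** *Every dynamically convex star-shaped domain $X\subset\mathbb R^4$ satisfies*
$$c_Z(X)=c_1^{\rm ECH}(X)=T_{\min}(\partial X).$$
*In particular, $T_{\min}$ is monotone under symplectic embeddings of such domains.*

Gutt and Ramos have announced a dynamically convex domain with $c_1^{\rm EH}<c_1^{\rm GH}$ (see [LZ, Remark 1.27]). I have not seen that example. By Corollary B it cannot be four-dimensional.

**Theorem C.** *For a dynamically convex contact form on $S^3$, any two distinct periodic orbits have positive linking number. Every nonempty finite collection of periodic orbits binds an open book whose pages are global surfaces of section. In particular, it is a fibered link.*

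By [HP], Theorem C applies to the lift to $S^3$ of the geodesic flow of any strictly $1/4$-pinched Riemannian two-sphere. The pinching constant in [FH] is about $0.72$.

I do not prove right-handedness itself. The proof shows that every periodic orbit links positively with every invariant measure, but it does not treat two non-periodic measures.

### Method

The key idea comes from Hryniewicz, Salomão and Siefring [HSS2]. They make a symplectic disk spanning an orbit holomorphic and impose fast decay at infinity. The index bound then gives automatic transversality, and the resulting planes sweep out the filling.

In §3 we apply this idea to symplectic surfaces of any genus, with any number of ends. A Borsuk–Ulam argument shows that such a surface must break unless it is a disk spanning a Hopf orbit. In §4 we deduce that its boundary links positively with all invariant measures. In §5 we combine this with the Thurston norm to show that *every* periodic orbit bounds a symplectic surface.

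## 2. Preliminaries

### Orbits and linking

Let $Y=S^3$ with its standard contact structure $\xi$. Dynamically convex forms are tight [HWZ4], so by [El] it suffices to consider contact forms $\lambda$ for $\xi$. Such a form identifies $(\mathbb R\times Y,d(e^a\lambda))$ with $\mathbb C^2\setminus0$. We call $a$ the height.

Winding numbers, indices $\mathrm{CZ}$ and transverse rotation numbers $\rho$ refer to a global trivialization of $\xi$. For degenerate orbits we use the lower semicontinuous index. Thus $\mathrm{CZ}\ge3$ is equivalent to $\rho>1$.

An *orbit* is an embedded periodic orbit. An *orbit set* is a finite sum $\alpha=\sum m_xx$ of orbits with positive integer coefficients. Its action is $T(\alpha)=\sum m_xT(x)$.

Call $\lambda$ *$T$-admissible* if it is nondegenerate and all orbits of period at most $T$ have $\mathrm{CZ}\ge3$. Any contact form is a $C^\infty$-limit of nondegenerate forms that keep a given finite set of orbits. If its orbits of period at most $T$ have $\mathrm{CZ}\ge3$, these forms are eventually $T$-admissible, by lower semicontinuity.

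Put $\ell_\alpha=\sum m_x\operatorname{lk}(\cdot,x)$. For an orbit $x$, define Hutchings's knot filtration [Hu] by
$$F_x(\alpha)=\sum_{y\ne x}m_y\operatorname{lk}(x,y)+m_x\big(\rho(x)+\operatorname{sl}(x)\big).$$

Blow up $Y$ along the orbits of $\alpha$. The Reeb field $R_\lambda$ extends to the resulting compact manifold and is tangent to its boundary. Represent $\ell_\alpha$ there by a closed form $\beta$. For an invariant probability measure $\mu$, put $\ell_\alpha(\mu)=\int\beta(R_\lambda)\,d\mu$. If $\mu$ is carried by an orbit $x$, or by the boundary torus over $x$, this equals $F_x(\alpha)/T(x)$.

Call $\alpha$ *positive* if $\ell_\alpha(\mu)>0$ for all ergodic $\mu$. We use three facts.

- **(S1)** If $\alpha$ is positive, then $\ell_\alpha$ is the class of a fibration over the circle. Indeed, the average of $\beta$ over a long time interval of the flow is positive on $R_\lambda$.
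- **(S2)** If $\alpha$ is positive and all $m_x=1$, then $\alpha$ binds an open book whose pages are global surfaces of section [Hr2, Theorem 1.3].
- **(S3)** A dynamically convex form has a positive Hopf orbit $H$. Indeed, some Hopf orbit bounds a disk-like global surface of section with bounded return time ([HWZ3], [FH, Proposition 2.8]), and $F_H(H)=\rho(H)-1>0$.

### Ends of holomorphic curves

Let $\lambda$ be nondegenerate. Fix a $\lambda$-compatible cylindrical almost complex structure $J_\infty$ on $\mathbb R\times Y$. Let $\mathcal J$ be the set of compatible almost complex structures on $\mathbb C^2$ that equal $J_\infty$ outside a compact set. All curves have finite energy. They may be disconnected or multiply covered unless stated otherwise.

Near $\mathbb R\times x$ use coordinates $(s,t,z)\in\mathbb R\times\mathbb R/\mathbb Z\times\mathbb C$ with $a=T(x)s$. A positive end of multiplicity $q$ is the graph of an exponentially decaying function $U$ on $[s_0,\infty)\times\mathbb R/q\mathbb Z$. Its $q$ *sheets* are the functions $U(s,t+i)$. The equation for $U$ has linearization $\partial_s-A_x$ at zero, where $A_x$ is the asymptotic operator.

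On each cover $\mathbb R/Q\mathbb Z$, the winding number of an eigenfunction of $A_x$ is a nondecreasing function of the eigenvalue and takes each integer value twice [HWZ1]. Call the winding number divided by $Q$ the *slope*. Negative eigenvalues have slope at most $\rho(x)$, and positive ones have slope at least $\rho(x)$. So **if $\mathrm{CZ}(x)\ge3$, all eigenvalues of slope at most $1$ are negative.**

By Siefring [Si1], two distinct sheets $\sigma,\tau$ at $x$ satisfy, on a common cover,
$$\sigma-\tau=e^{\nu s}(v(t)+o(1)),$$
where $v$ is an eigenfunction with eigenvalue $\nu<0$. Let $d(\sigma,\tau)$ be its slope, and put $d(\sigma,\sigma)=-\infty$. Comparing decay rates gives the ultrametric inequality
$$d(\sigma,\tau)\le\max\{d(\sigma,\sigma'),d(\sigma',\tau)\}.$$

Write $\partial_R$ for the slice at height $R$. Let $e$ be an end of multiplicity $q$ at $x$, with a sheet $\sigma$. Let $C$ be a curve with positive ends $\alpha$ that does not contain $e$. Where both are $J_\infty$-holomorphic, positivity of intersections shows that $\operatorname{lk}(\partial_Re,\partial_RC)$ is nondecreasing in $R$. For large $R$,
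$$\operatorname{lk}(\partial_Re,\partial_RC)=q\Big(\sum_{y\ne x}m_y\operatorname{lk}(x,y)+m_x\operatorname{sl}(x)+\sum_\tau d(\sigma,\tau)\Big),\tag{1}$$
where $\tau$ runs over the $m_x$ sheets of $C$ at $x$.

A connected simple curve in $\mathbb C^2$ of genus $g$ with $n$ ends satisfies the adjunction formula [Si2]
$$\operatorname{sl}(\partial_RC)=2g-2+n+2\Delta\qquad(R\gg0).\tag{2}$$
Here $\Delta\ge0$, with equality exactly when $C$ is embedded.

**Lemma 1.** *Let $U$ be a holomorphic end, possibly $U=0$. Let $v$ be an eigenfunction on the same cover with eigenvalue $\nu<0$. For some $\varepsilon>0$, some $s_0$, and all small $b\in\mathbb R$, there is a holomorphic end*
$$U+be^{\nu s}v+O\big(|b|e^{(\nu-\varepsilon)s}\big),\qquad s\ge s_0.$$

*Proof.* Choose $\varepsilon$ small, with $\nu-\varepsilon$ outside the spectrum. Substitute $U+be^{\nu s}v+w$ into the equation, with $w$ in the Hölder space of weight $e^{(\nu-\varepsilon)s}$. The result has the same weight, because $U$ decays exponentially and $e^{\nu s}v$ solves the linear equation.

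For large $s_0$, the derivative in $w$ is a small perturbation of $\partial_s-A_x$. This operator has a bounded right inverse on the half-cylinder. Apply the implicit function theorem. ∎

### Symplectic spanning surfaces

Call a transverse link $L$ *null* if some properly embedded symplectic surface in $\mathbb C^2$ equals the cone over $L$ outside a compact set.

Let $B$ be a closed braid in a standard neighborhood of a transverse knot $\kappa$. Shrinking $B$ towards $\kappa$ gives a transverse link $\kappa(B)$, well defined up to transverse isotopy. The following facts are standard; (b) goes back to Rudolph [Ru].

**Lemma 2.**

(a) *Being null is invariant under transverse isotopy.*

(b) *Suppose $B'$ is obtained from $B$ by multiplying by conjugates of positive half twists. If $L_0\cup\kappa(B)$ is null, so is $L_0\cup\kappa(B')$.*

(c) *Finitely many holomorphic ends with pairwise distinct sheets are the ends of an embedded $J$-curve, for some $J\in\mathcal J$, if and only if their slice at large height is null. This holds if they are the ends of a symplectic surface with finitely many singular points, near each of which it is a simple holomorphic curve for a compatible structure.*

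*Proof.* (a) The trace of a sufficiently slow transverse isotopy is symplectic.

(b) Join $B$ to $B'$ by a braided surface over an annulus whose branch points are modeled on $z^2=a+it$. Rescale $z$ by a small constant. Near the branch points the tangent planes remain complex lines. Elsewhere they become almost tangent to the cone over $\kappa$. So the surface becomes symplectic.

(c) A $C^1$-small graph over a cone is symplectic. Replacing $U(s,t)$ by $U(\chi(s),t)$ for a suitable $\chi$ therefore interpolates between an end and the cone over one of its slices. An embedded symplectic surface that is $J_\infty$-holomorphic at infinity is holomorphic for some $J\in\mathcal J$. Finally, holomorphic singularities can be perturbed to positive double points [Mc, MW], and these can be smoothed symplectically. ∎

## 3. Breaking down to Hopf orbits

A nonempty orbit set is *fillable* if it is the set of ends, counted with multiplicity, of a $J$-curve in $\mathbb C^2$ for some $J\in\mathcal J$.

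A *chain* from $\alpha$ to $\beta$ is a finite sequence of $J_\infty$-curves in $\mathbb R\times Y$. The first has positive ends $\alpha$ and the last has negative ends $\beta$. The negative ends of each curve equal the positive ends of the next, as orbit sets. The total $d\lambda$-area is $T(\alpha)-T(\beta)$.

Write $\alpha\succeq\beta$ if such a chain exists. This relation is reflexive, transitive and compatible with sums.

**Theorem 3.** *Let $\lambda$ be $T$-admissible and let $\alpha$ be fillable with $T(\alpha)\le T$. Then*
$$\alpha\succeq H_1+\dots+H_l\qquad(l\ge1)$$
*for Hopf orbits $H_i$ with the following property: every point of $\mathbb R\times(Y\setminus H_i)$ lies on a $J_\infty$-holomorphic plane asymptotic to $H_i$.*

Call a fillable $\alpha$ *minimal* if both of the following hold:

- $\alpha$ is not a sum of two fillable orbit sets;
- there is no fillable $\beta$ with $\alpha\succeq\beta$ and $T(\beta)<T(\alpha)$.

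There are finitely many orbit sets of action at most $T$. By induction on the action, it suffices to show that a minimal $\alpha$ is a Hopf orbit with the stated property. Fix a minimal $\alpha$ for the rest of this section. Every curve filling it is connected and simple.

### Step 1. A reference curve

For a curve filling $\alpha$ with $n$ ends, put $r=0$ if $n\ge2$. Put $r=1/q$ if it has a single end of multiplicity $q$. We construct an embedded $J$-curve $S$ filling $\alpha$ such that:

- **(i)** $d(\sigma,\sigma')>r$ for any two distinct sheets at the same orbit;
- **(ii)** either $n=q=1$ and the sheet is zero, or $d(\sigma,0)>r$ for every sheet $\sigma$.

Lemma 2(c) gives an embedded curve to start from.

If $n=q=1$, replace its end by the zero end, using Lemma 2.

Suppose $n=1$ and $q=2$. The difference of the two sheets changes sign under $t\mapsto t+1$, so its slope lies in $\frac12+\mathbb Z$. If the slope is at least $3/2$, then (i) holds, and (ii) follows from the ultrametric inequality.

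Otherwise the braid at infinity has writhe at most $1$. By Lemma 2(b) we can replace it by a full positive twist. Lemma 1 realizes this braid by two ends of multiplicity one, so we are reduced to $n=2$.

In the remaining cases, choose for each end $e$ an eigenfunction $v_e$ on $\mathbb R/q_e\mathbb Z$. Take winding number $1$ if $n\ge2$, and $q-1$ if $n=1$ and $q\ge3$. Its eigenvalue is negative and its slope exceeds $r$. Its $q_e$ translates are distinct, since its winding number is prime to $q_e$.

Apply Lemma 1 with small parameters $b_e$. Consider the difference of two sheets, or of a sheet and zero. It acquires a term $e^{\nu s}(v+o(1))$, where $\nu$ is the largest of the chosen eigenvalues involved and $v$ depends linearly and nontrivially on $(b_e)$. For generic $(b_e)$ this does not cancel the old leading term. So the new difference has slope greater than $r$. Attach the new ends with a cutoff and apply Lemma 2(c). This gives $S$.

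Let $g$ be the genus of $S$, and put
$$w_e=rq_e,\qquad c=\sum_e(w_e+1),\qquad k=g+c-2.$$
Then $c=n$ if $n\ge2$, and $c=2$ if $n=1$. In both cases $c\ge2$.

Say that a curve $C$ with positive ends $\alpha$ *matches* $S$ if its sheets are in bijection with those of $S$, with $d\le r$ for corresponding sheets. By (i) the bijection is unique. It therefore commutes with $t\mapsto t+1$ and identifies the ends of $C$ with those of $S$. It also preserves the slopes between distinct sheets. By (2), a matching curve in $\mathbb C^2$ has genus at most $g$, with equality exactly when it is embedded.

### Step 2. Compactness

**Lemma 4.**

(a) *Let $J_i\to J$ in $\mathcal J$, with $J_i=J$ outside a fixed compact set. Let $C_i$ be $J_i$-curves of bounded genus that fill $\alpha$ and meet a fixed compact set. A subsequence converges to a building whose main level has exactly one nonconstant component. This component is simple and fills $\alpha$. The nonconstant components of the upper levels cover trivial cylinders.*

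(b) *Let $C_i$ match $S$ and be $J_\infty$-holomorphic above a fixed height. Suppose that there they converge on compact sets, as currents and as sets, to a curve $C$ with positive ends $\alpha$. Then $C$ matches $S$.*

*Proof.* (a) Apply SFT compactness [BEHWZ]. The main level has fillable ends $\beta$, and $\alpha\succeq\beta$. By minimality $T(\beta)=T(\alpha)$. So the upper levels have zero $d\lambda$-area, and $\beta=\alpha$. Closed components are constant by exactness. The remaining assertions follow from minimality.

(b) We first show that every sheet $\sigma$ of $S$ satisfies
$$\sum_{\tau\in C}d(\sigma,\tau)\le r+\sum_{\sigma'\in S,\ \sigma'\ne\sigma}d(\sigma,\sigma'),\tag{3}$$
with sums over the sheets at the same orbit.

This is clear if $C$ contains the end $e$ of $\sigma$. Otherwise choose $R$ so large that (1) holds for $C$. For large $i$,
$$\operatorname{lk}(\partial_Re,\partial_RC)=\operatorname{lk}(\partial_Re,\partial_RC_i)\le\lim_{R'\to\infty}\operatorname{lk}(\partial_{R'}e,\partial_{R'}C_i).$$
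Since $C_i$ matches $S$, it satisfies (3). By (1), so does $C$.

Now fix an orbit. For $u\ge r$, let $n_S(\sigma,u)$ and $n_C(\sigma,u)$ count the sheets of $S$ and of $C$ in the ball $\{\tau:d(\sigma,\tau)\le u\}$. The balls with $u=r$ are disjoint by (i). Call $\sigma$ *empty* if $n_C(\sigma,r)=0$. If no sheet is empty, then $C$ matches $S$ at this orbit, because the two curves have equally many sheets.

Suppose some sheet is empty. Start with a ball containing all sheets and decrease $u$. We maintain a ball that contains an empty sheet and satisfies $n_C\le n_S$. When it splits, consider the smaller balls containing sheets of $S$.

- If one has $n_C<n_S$, it contains an empty sheet, and we pass to it.
- Otherwise all have $n_C=n_S$, and we pass to one containing an empty sheet.

We end with an empty $\sigma$ such that $n_C(\sigma,u)\le n_S(\sigma,u)$ for all $u\ge r$. For this sheet, the left side of (3) minus the right side is
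$$\int_r^\infty\big(n_S(\sigma,u)-n_C(\sigma,u)\big)\,du>0.$$
This contradicts (3). ∎

### Step 3. Automatic transversality

At each orbit choose a weight $\delta<0$ just above the eigenvalues of slope $r$, on a common cover. Let $C$ be an embedded matching $J$-curve. By (i), it has an embedded tubular neighborhood whose radius along the ends is a small multiple of $e^{\delta s}$.

Consider graphs of normal sections in the Hölder space of weight $e^{\delta s}$. We use the standard weighted theory of the normal Cauchy–Riemann operator $\mathbf D$ [HWZ2, We]. The normal bundle has relative Chern number $2g-2+n$, and the weighted index at $e$ is $2w_e+1$. Thus
$$\operatorname{ind}\mathbf D=2(g+c-1).$$
A nonzero $v\in\ker\mathbf D$ has isolated positive zeros and asymptotic winding numbers $\operatorname{wind}_e(v)\le w_e$. These satisfy
$$\#v^{-1}(0)+\sum_e\big(w_e-\operatorname{wind}_e(v)\big)=2g-2+c.\tag{4}$$

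The operator $\mathbf D$ is onto even when restricted to sections vanishing at a given point $y$. Indeed, a nonzero cokernel element solves the adjoint equation with at most a simple pole at $y$. Its corresponding count of zeros would be
$$(2g-2)-(2g-3+c)=1-c<0,$$
which is impossible. So the holomorphic graphs through $y$ form a manifold of dimension $2k$. They persist under small changes of $y$, and of $J$ on a compact set.

These graphs include all matching curves close to $C$. To see this, let $C_i\to C$ as in Lemma 4. Since $C$ has maximal genus and the same number of ends as $C_i$, the Euler characteristic excludes nodes and upper levels. So the convergence is smooth, uniformly on the ends.

Suppose a sheet $U_i$ of $C_i$ is close to the sheet $\sigma$ of $C$ on a fixed high circle. For $\sigma'\ne\sigma$, monotonicity of winding numbers gives $d(U_i,\sigma')\ge d(\sigma,\sigma')>r$. Hence $U_i$ is matched with $\sigma$, and $U_i-\sigma$ has weight $\delta$.

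This difference solves a small perturbation of $(\partial_s-A_x)v=0$. As $\delta$ is not an eigenvalue, its weighted norm is bounded by a constant times its norm on a fixed compact annulus. The latter tends to zero.

### Step 4. Proof that $k=0$

Suppose $k\ge1$, and fix $p\in S$. Let $\mathcal M$ be the set of $J$-curves that match $S$ and pass through $p$. Give it the Hausdorff metric on the sets $\widehat C=C\cup\{\infty\}\subset S^4$.

By Lemma 4, $\mathcal M$ is compact. By Step 3, its embedded curves form an open subset that is a $2k$-manifold. Let $Z\subset\mathcal M$ be the complement of this subset.

**A degree obstruction.** Choose $J$ generic near $p$, keeping it fixed along $S$. Every curve of $\mathcal M$ other than $S$ has an injective point near $p$ and off $S$. So the usual Sard–Smale argument applies in the weighted spaces.

It shows that the matching curves of genus $g'<g$, with a marked point mapping to $p$, form a manifold of dimension $2(g'+c-2)\le2k-2$. These manifolds cover $Z$ by locally Lipschitz maps. Thus $Z$ has Hausdorff dimension, and hence covering dimension, at most $2k-2$.

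Let $\mathcal U\subset\mathcal M$ be a small open coordinate ball about $S$. Use Čech cohomology with $\mathbb Z/2$ coefficients. Since $\check H^{2k-1}(Z)=0$, both maps in
$$H_c^{2k}(\mathcal U)\to H_c^{2k}(\mathcal M\setminus Z)\to\check H^{2k}(\mathcal M)$$
are injective. So the connecting map $\check H^{2k-1}(\mathcal M\setminus\mathcal U)\to H_c^{2k}(\mathcal U)$ is zero. That map is restriction to $\partial\mathcal U$ followed by an isomorphism. Therefore:

$$\text{every continuous map }\mathcal M\setminus\mathcal U\to S^{2k-1}\text{ has even degree on }\partial\mathcal U.\tag{5}$$

We will contradict (5) by intersecting the curves with $S$ and using the Abel–Jacobi map. Smith [Sm] uses that map to compute Gromov invariants in a different setting.

**Phases.** Let $\bar S$ be the closed Riemann surface obtained by filling in the punctures $p_e$, and put $S^\circ=S\setminus\{p\}$. Put $d_0=2g-3+c$, so that
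$$d_0\ge2g-1,\qquad d_0-g+1=k.$$
Fix a divisor $D_0$ of degree $d_0$ supported in $\bar S\setminus S^\circ$.

A *phase* is a pair $(D,\varphi)$. Here $D$ is an effective divisor of degree $d_0$, and $\varphi:S^\circ\setminus D\to S^1$ is a continuous map with winding number $D(y)-D_0(y)$ around each $y\in\bar S$.

In a *family of phases* over a compact metric space $B$, we require the set $\{(b,y):y\in S^\circ\setminus D_b\}$ to be open and $\varphi$ to be continuous on it. Winding numbers around small circles then show that $D_b$ depends continuously on $b$.

**Lemma 5.** *A family of phases over $B$ determines a homotopy class of maps $B\to S^{2k-1}$, compatibly with pullback. If $B=S^{2k-1}$, $D_{-b}=D_b$ and $\varphi_{-b}=-\varphi_b$, then this class has odd degree.*

*Proof.* Trivialize $\mathcal O(D_0)$ over $S^\circ$ by its canonical section. For a harmonic $(0,1)$-form $\eta$, let $E_\eta$ be the kernel of $\bar\partial+\eta$ on $\mathcal O(D_0)$. By Riemann–Roch, these spaces form a vector bundle of rank $k$ over $\mathbb C^g$. Fix a unitary trivialization of this bundle.

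Given a phase, consider triples $(\eta,s,h)$ such that $s\in E_\eta$ has norm one and divisor $D$, the function $h:S^\circ\setminus D\to\mathbb R$ is continuous, and
$$s/|s|=e^{ih}\varphi.$$

The forms $\eta$ admitting a section with divisor $D$ form a coset of the lattice $H^1(\bar S;\mathbb Z)$. For each of them the section is unique up to scale. The map $(s/|s|)/\varphi$ has zero winding around every point, so it defines a class in $H^1(\bar S;\mathbb Z)$. Changing $\eta$ by a lattice element shifts this class by that element. Hence the class vanishes for exactly one $\eta$.

The triples thus form a single free orbit of the $\mathbb R$-action $(\eta,s,h)\mapsto(\eta,e^{it}s,h+t)$. In a family they can be chosen continuously near any given $b$, because the class above can be evaluated on fixed loops avoiding $D_b$. So they form a principal $\mathbb R$-bundle over $B$. This bundle has a section, unique up to homotopy. The component $s$ of a section is the required map to $S^{2k-1}$.

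In the symmetric case, $(\eta,s,h)\mapsto(\eta,-s,h)$ lifts the antipodal map and commutes with the $\mathbb R$-action. Choose a section of the quotient bundle over $\mathbb RP^{2k-1}$. The resulting map is odd, so it has odd degree by Borsuk's theorem. ∎

**The phase of a curve.** By Lemma 4(a), some point $y_0\in\mathbb C^2$ lies on no curve of $\mathcal M$: take it high above a point of $Y$ that is not on an orbit of $\alpha$. Identify $S^4\setminus\{y_0\}$ with $\mathbb R^4$. Each $\widehat C$ is now a compact $2$-cycle of finite area in $\mathbb R^4$.

For $y\notin\widehat C$, let $\pi_y$ be radial projection from $y$ to the unit sphere $S^3$. Define the solid-angle function
$$\varphi_C(y)=\exp\Big(2\pi i\int_{\widehat C}\pi_y^*\vartheta\Big).$$
Here $\vartheta$ is a primitive of the normalized volume form on the complement of a point missed by $\pi_y(\widehat C)$. Changing this choice changes the integral by an integer.

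This function is jointly continuous in $(C,y)$. Indeed, convergence in $\mathcal M$ implies convergence of currents by Lemma 4, and the ends have uniformly small spherical area. With the appropriate sign convention, the degree of $\varphi_C$ on a loop is the linking number of the loop with $\widehat C$, by the Gauss integral.

For $C\ne S$, let $\operatorname{wind}_e(C)\le w_e$ be the asymptotic winding number of the difference of corresponding ends. By (1),
$$\operatorname{lk}(\partial_Re,\partial_RC)=l_e+\operatorname{wind}_e(C)\qquad(R\gg0).$$
The integers $l_e$ do not depend on $C$, and $\sum l_e=\operatorname{sl}(\partial_RS)=2g-2+n$. Put
$$D_0=\sum_e(l_e+w_e)p_e-p,$$
$$D_C=\sum_{y\in S}(C\cdot S)_y\,y-p+\sum_e\big(w_e-\operatorname{wind}_e(C)\big)p_e.$$

Then $D_0$ has degree $d_0$, and $D_C$ is effective. The winding numbers of $\varphi_C|_{S^\circ}$ are given by $D_C-D_0$. They sum to zero, so $D_C$ also has degree $d_0$. We have obtained a family of phases over $\mathcal M\setminus\mathcal U$.

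**The degree on $\partial\mathcal U$.** The curves in $\overline{\mathcal U}$ are graphs $C_v$ of sections $\zeta_v=v+o(|v|)$. Here $v$ ranges over a small ball in $\{v\in\ker\mathbf D:v(p)=0\}\cong\mathbb R^{2k}$.

Trivialize the normal bundle of $S$, and write $(y,z)$ for points of the tubular neighborhood. The set of triples $(v,y,z)$ with $z\ne\zeta_v(y)$ is homeomorphic to the product of a ball, $S$ and a punctured disk. On this set the function
$$\varphi_{C_v}(y,z)\,\frac{|\zeta_v(y)-z|}{\zeta_v(y)-z}$$
has degree zero around the puncture of the disk. It therefore equals $f(y)e^{ih(v,y,z)}$ for continuous functions $f$ and $h$, with $h$ real. Setting $z=0$ gives
$$\varphi_{C_v}|_S=e^{ih}f\,\zeta_v/|\zeta_v|.$$

On $\partial\mathcal U$, first scale $h$ to zero. Then replace $\zeta_v$ by $\zeta_{tv}/t$ and let $t\to0$. By (4), this is a homotopy through families of phases, including at $t=0$. It ends at $f\,v/|v|$, which is odd in $v$.

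Lemma 5 now contradicts (5). Hence $k=0$, that is, $g=0$ and $c=2$.

### Step 5. The sweep

All matching curves are now embedded. Let $J_\tau$ be the image of $J$ under the dilation $a\mapsto a-\tau$. Consider the pairs $(\tau,y)\in\mathbb R\times\mathbb C^2$ such that some $J_\tau$-curve matching $S$ passes through $y$. This set is nonempty. It is open by Step 3 and closed by Lemma 4. So it is all of $\mathbb R\times\mathbb C^2$.

Take $y=0$ and $\tau\to\infty$. Undoing the dilations gives $J$-curves through the origin, and Lemma 4(a) applies to them. Their upper levels are trivial. So a subsequence of the original curves converges on compact subsets of $\mathbb R\times Y$ to the trivial cylinders over $\alpha$.

By Lemma 4(b), these cylinders match $S$. This excludes the second alternative in (ii). Thus $\alpha$ is a single orbit $H$ of multiplicity one, and the matching curves are the embedded fast planes of [HSS2]. By (2), $\operatorname{sl}(H)=-1$.

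We finish as in [HSS2]. Let $y\in Y\setminus H$. By Lemma 4(a), for large $a$ the matching $J$-plane $C$ through $(a,y)$ lies above a height beyond which $J=J_\infty$. Its translates are the planes required in Theorem 3.

The upward translates of $C$ also match $S$. They are disjoint from $C$, because by (1) the intersection number is at most $\operatorname{sl}(H)+1=0$. So $C$ projects injectively to $Y$. The normal component of $\partial_a$ is a nonzero element of $\ker\mathbf D$, and by (4) it has no zeros. So the projection is also an immersion.

A large disk in $C$ therefore projects to an embedded disk whose boundary is isotopic to $H$. Hence $H$ is a Hopf orbit. This proves Theorem 3. ∎

## 4. Fillable orbit sets are positive

**Proposition 6.** *Under the hypotheses of Theorem 3, $F_x(\alpha)>0$ for every orbit $x$.*

*Proof.* Consider a curve with positive ends $\beta_+$ and negative ends $\beta_-$. Discard the components covering $\mathbb R\times x$, which contribute nothing to $F_x(\beta_+)-F_x(\beta_-)$.

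The intersection number of the remaining components with $\mathbb R\times x$ is the difference between the linking numbers with $x$ of a high slice and a low slice. Positive ends at $x$ have slope at most $\rho(x)$, and negative ends have slope at least $\rho(x)$. So this intersection number is at most $F_x(\beta_+)-F_x(\beta_-)$.

It follows that $F_x(\alpha)\ge\sum F_x(H_i)$. If $x\ne H_i$, a plane asymptotic to $H_i$ meets $\mathbb R\times x$, so $F_x(H_i)\ge1$. If $x=H_i$, then $F_x(H_i)=\rho(x)-1>0$. ∎

To treat other measures, and degenerate forms, we use the following setting. Let $\lambda_i\to\lambda$ in $C^\infty$ be $T$-admissible forms, with convergent cylindrical almost complex structures. Let $\alpha$ be an orbit set common to all these forms. Assume that, for each $\lambda_i$, it is fillable and has action at most $T$.

Let $P$ be the union of the $\lambda$-orbits of period at most the $\lambda$-action $T(\alpha)$. This set is compact and invariant.

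A curve in a $\lambda_i$-chain starting at $\alpha$ has uniformly bounded area in every window $[a-3,a+3]\times Y$. We use Gromov compactness for currents [Ta, Proposition 3.3]. After translation and passage to a subsequence, such pieces converge in the open window to a holomorphic subvariety, as currents and as sets.

A component of the limit with zero $d\lambda$-area is a cylinder over a trajectory. Every slice of the approximating curves has $\int\lambda_i\le T(\alpha)+o(1)$. So this trajectory is closed and lies in $P$. Arguing by contradiction, we obtain:

**(W)** *For each compact $Q\subset Y\setminus P$ there is $\varepsilon>0$ such that the following holds for large $i$. If a curve in a $\lambda_i$-chain starting at $\alpha$ meets $\{a\}\times Q$, it has $d\lambda_i$-area at least $\varepsilon$ in $[a-1,a+1]\times Y$.*

**Proposition 7.** *In this setting, $\ell_\alpha(\mu)>0$ for every ergodic measure $\mu$ of the Reeb flow of $\lambda$ that is not carried by an orbit in $P$.*

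*Proof.* The argument follows the ergodic method of [HSS1]. We have $\mu(P)=0$. Choose $p\in\operatorname{supp}\mu\setminus P$ and a compact neighborhood $Q$ of $p$ disjoint from $P$. For large $i$, Theorem 3 gives a chain from $\alpha$ to $\emptyset$ that meets $\mathbb R\times\{p\}$. Its projection $\Sigma_i$ to $Y$ is a $2$-chain with boundary $\alpha$.

The total $d\lambda_i$-area is at most $T$. By (W), the part of the chain over $Q$ is covered by a bounded number of windows. Pass to a subsequence along which all these pieces converge.

Let $\Sigma_\infty$ be the compact set of accumulation points of the sets $\Sigma_i\cap Q$. It lies in the projections of finitely many holomorphic subvarieties having no cylindrical components. Each trajectory therefore meets $\Sigma_\infty$ at only countably many times, so $\mu(\Sigma_\infty)=0$. Hence there is an open ball $B\subset Q$ with $\mu(B)>0$ that misses $\Sigma_i$ for all large $i$.

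One of the limiting subvarieties meets the cylinder over the trajectory of $p$ at an isolated point above $p$. This intersection is positive, and so it is stable. Thus $p$ has a neighborhood $V$ such that, for large $i$, every $\lambda_i$-trajectory through a point of $V$ meets $\Sigma_i$ within time $1$, forwards or backwards. Also $\mu(V)>0$.

Take a $\mu$-generic point of $B$ and a large time $t$ at which it returns to $B$. Close its trajectory inside $B$ to get a loop $\gamma_t$. For fixed $t$ and large $i$, the $\lambda_i$-trajectory of the same point gives a loop homotopic to $\gamma_t$ in the complement of $\alpha$.

All intersections of this loop with $\Sigma_i$ lie on the trajectory, so all are positive. By the ergodic theorem there are at least $\varepsilon't$ of them, with $\varepsilon'>0$ independent of $t$. Therefore
$$\ell_\alpha(\mu)=\lim_{t\to\infty}\ell_\alpha(\gamma_t)/t\ge\varepsilon'.\qquad∎$$

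Taking a constant sequence in Proposition 7, and using Proposition 6, we obtain:

**Corollary 8.** *For a $T$-admissible form, every fillable orbit set of action at most $T$ is positive.*

## 5. Every periodic orbit is null

Use coordinates $(\zeta,z)$ on $\mathbb C^2$. Let $H=\{\zeta=0\}$ and $O=\{z=0\}$ be the two coordinate circles in $S^3$.

**Lemma 9.** *Let $K=O(B)$ be a transverse knot braided about $H$. Either $K$ is null, or there are positive integers $p,q$ with both of the following properties.*

1. *The class $p\ell_K+q\ell_H$ on the exterior of $K\cup H$ is not the class of a fibration.*
2. *For all large $j$, replacing $K$ by $p$ parallel copies and $H$ by $q$ parallel copies, each group with $j$ full positive twists, gives a null link.*

*Proof.* We combine Thurston's count of saddle tangencies with the braid foliations of Bennequin and Birman–Menasco.

*Choice of class.* Let $M$ be the exterior of $K\cup H$ and let $n$ be the number of strands. The map $\theta=\arg\zeta$ fibers $M$ by disks with $n$ holes, and represents $\ell_H$.

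We use two results from [Th, Theorems 2 and 3]:

- The Thurston norm is the maximum of finitely many integral linear functions.
- Near the class of a fibration it is linear, and equals minus the relative Euler class of the fibration.

Let $E$ be this linear function for the fibration $\theta$. By convexity, $\|\cdot\|\ge E$ everywhere. The set of $t\ge0$ for which $\|t\ell_K+\ell_H\|=E(t\ell_K+\ell_H)$ is a closed interval containing all small $t$.

If this interval is unbounded, put $(p,q)=(1,0)$. Otherwise its right endpoint is a positive rational number $p/q$. In the second case the norm is not linear near $y=p\ell_K+q\ell_H$, so property 1 holds. In both cases $\|y\|=E(y)$.

*The surface.* Choose a norm-minimizing surface $F$ dual to $y$. We may take its boundary to consist of coherently oriented parallel linear curves on each torus. Closed components are trivial in $H_2(M,\partial M)$, so we discard them. There are no disk components, since $\partial M$ is incompressible. Thus $-\chi(F)=\|y\|$.

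Put $N=pn$, and view $M$ inside the solid torus about $O$. The inner boundary of $F$ is an $N$-strand braid $B_{\rm in}$, which is a $p$-strand cable of $K$. The outer boundary, with its orientation reversed, is the $N$-strand braid $B_{\rm out}$ given by $q\theta+N\arg z=\text{const}$.

Make $\theta|_F$ Morse with distinct critical values. A regular level consists of some circles and $N$ arcs from the holes to the outer boundary. Every hole is joined to the outer boundary by an arc. So each circle bounds a disk containing no hole and no arc.

The isotopy class of the arc system therefore changes only at saddles between two distinct arcs. Call these saddles *essential*. Let $h_+$ and $h_-$ count the essential saddles at which the orientations of $F$ and of the fiber agree and disagree, respectively.

*All essential saddles are positive.* Consider the graph whose edges are the annuli of circle leaves. Its trivalent vertices are the saddles involving only circles. Its univalent vertices are the centers and the saddles at which a circle joins an arc.

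Each component of the graph has a vertex of the last kind, since $F$ has no closed component. In each component, the univalent vertices outnumber the trivalent ones by at most two. So there are at least as many inessential saddles as centers, and
$$h_++h_-\le-\chi(F)=E(y).$$

The arc systems alone, with only the essential saddles, sweep out a surface with the same boundary as $F$. It is homologous to $F$, since $H_2(M,\partial M)$ injects into $H_1(\partial M)$. Evaluating the Euler class on it gives $E(y)=h_+-h_-$. Hence $h_-=0$.

*The symplectic surface.* For each regular value of $\theta$, slide the $N$ outer endpoints along the arcs to the inner endpoints. This gives a path of $N$-point configurations in the disk. Its homotopy class changes only at essential saddles.

Near a positive saddle, $F$ is modeled on $\theta=\operatorname{Im}z^2$, oriented by $z$, with sliding parameter $\operatorname{Re}z^2$. This is the positive branch point of Lemma 2(b). Consequently, up to conjugacy, $B_{\rm in}$ is $B_{\rm out}$ times $h_+$ conjugates of positive half twists.

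The link at infinity of the complex curve $\zeta^qz^N=1$ is null. It consists of $O(B_{\rm out})$ and a $q$-strand braid near $H$. By Lemma 2(b) it remains null when $B_{\rm out}$ is replaced by $B_{\rm in}$.

If $(p,q)=(1,0)$, this says that $K$ is null. Otherwise, apply Lemma 2(b) near $K$ and near $H$. Any braid can be turned into any sufficiently high power of the full twist by multiplying it by a positive braid. This gives property 2. ∎

The next lemma makes room for the extra twists.

**Lemma 10.** *Let $\lambda$ be dynamically convex, let $L$ be a link of orbits, and let $j$ and $T$ be given. There is a $T$-admissible form for $\xi$ for which the components of $L$ are orbits with $\rho>j$. Their periods can be taken arbitrarily close to the original ones.*

*Proof.* Let $G$ be the $2$-homogeneous Hamiltonian on $\mathbb R^4\setminus0$ whose flow on $\{G=1\}$ is the Reeb flow. Let $z$ be a normal coordinate near $L$, extended to be constant along rays.

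Given $M$ and a small $\varepsilon>0$, choose a function $\chi(u)$ that equals $Mu^2$ near $0$, is constant for $u\ge\varepsilon$, and satisfies
$$0\le\chi'\le\varepsilon,\qquad\chi''\ge-\varepsilon.$$
To construct it, let $\chi'$ rise with slope $2M$ on a very short interval and then fall slowly to zero.

Put $G_\varepsilon=(1+\chi(|z|))G$. The Hessian of $|z|$ is bounded below. So on a fixed shell around $\{G=1\}$,
$$\|G_\varepsilon-G\|_{C^1}\le C\varepsilon,\qquad\operatorname{Hess}G_\varepsilon\ge\operatorname{Hess}G-C\varepsilon.$$

The components of $L$ remain orbits with the same periods. Their transverse linearized Hamiltonians gain a positive definite term proportional to $M$ and independent of $\varepsilon$. Fix $M$ so large that their rotation numbers exceed $j$.

We claim that, for small $\varepsilon$, all orbits of period at most $T$ have $\mathrm{CZ}\ge3$. Otherwise, as $\varepsilon\to0$, a sequence of orbits with $\mathrm{CZ}\le2$ converges uniformly to a periodic orbit of $G$, possibly multiply covered.

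For a $2$-homogeneous Hamiltonian, the Reeb index is one more than the lower semicontinuous index of the linearized flow in $\mathbb R^4$. The latter index is monotone in the Hessian. By the lower bound above and lower semicontinuity, the indices of the approximating orbits are eventually at least the index of the limit. This contradicts dynamical convexity.

Finally, make a small nondegenerate perturbation that keeps $L$. ∎

**Theorem 11.** *Every orbit $K$ of a dynamically convex form $\lambda$ is null.*

*Proof.* By (S2) and (S3), some Hopf orbit $H$ binds an open book with disk pages transverse to the flow. Identify it with the standard open book $\theta=\arg\zeta$. If $K\ne H$, then $K$ is a closed braid.

Both $\lambda$ and the standard form $\lambda_0$ are adapted to this open book. Giroux's argument [Gi] joins them by linear paths of contact forms
$$\lambda\rightsquigarrow\lambda+tf\,d\theta\rightsquigarrow\lambda_0+tf\,d\theta\rightsquigarrow\lambda_0.$$
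Here $t$ is large, and $f$ is a nondecreasing function of $|\zeta|$ that equals $|\zeta|^2$ near $H$ and is constant away from $H$.

The link $K\cup H$ stays transverse along the first two paths. Before the third, shrink $K$ towards $O$ through closed braids, so that it stays transverse there too. Gray stability and transverse isotopy extension now give a contactomorphism taking $H$ to $\{\zeta=0\}$ and, if $K\ne H$, taking $K$ to some $O(B)$. It is contact isotopic to the identity [El], so it preserves null links. In particular $H$ is null, and we may assume $K\ne H$.

Suppose $K$ is not null. Take $p$, $q$ and a large $j$ from Lemma 9, measuring twists in the global trivialization. Put $\alpha=pK+qH$ and $T=T(\alpha)+1$. Let $\lambda'$ be the form given by Lemma 10 for $K\cup H$.

For $\lambda'$, the eigenvalues of winding number $j$ at $K$ and at $H$ are negative. Lemma 1, applied to $U=0$ with distinct parameters, gives $p$ ends at $K$ and $q$ ends at $H$. Each group forms $j$ full twists. By property 2 and Lemma 2(c), $\alpha$ is fillable for $\lambda'$.

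By Corollary 8, $\alpha$ is positive. By (S1), $p\ell_K+q\ell_H$ is then the class of a fibration. This contradicts property 1. ∎

## 6. Proofs of the main theorems

Let $\lambda$ be dynamically convex and let $K$ be an orbit. Fix $T>T(K)$, and choose $T$-admissible forms $\lambda_i\to\lambda$ that keep $K$. By Theorem 11 and Lemma 2(c), $K$ is fillable for every $\lambda_i$. So we are in the setting of §4 with $\alpha=K$.

**Proof of Theorem C.** Let $x\ne K$ be another orbit. We may choose the $\lambda_i$ to keep $x$ as well. Proposition 6 then gives $\operatorname{lk}(K,x)=F_x(K)>0$.

By (2), $\operatorname{sl}(K)\ge-1$. Hence, for $\lambda$ itself, $F_K(K)\ge\rho(K)-1>0$. Proposition 7 gives $\ell_K(\mu)>0$ for every non-periodic ergodic measure $\mu$.

Both $F_x(\alpha)$ and $\ell_\alpha(\mu)$ are additive in $\alpha$. So every nonempty link of orbits is positive, and (S2) completes the proof. ∎

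**Proof of Theorem A.** Let $K$ be a systole. Then $P$ is the union of all systoles.

Consider any sequence of orbits of $\lambda$, or of the $\lambda_i$, whose periods tend to $T_{\min}$. A subsequence converges smoothly to a systole. The limit is traversed only once, because $T_{\min}$ is minimal. So the terms of the subsequence eventually have the transverse knot type of the limit.

It follows that $P=P_1\sqcup P_2$ with both sets compact, where $P_1$ is the union of the Hopf systoles. Choose disjoint open neighborhoods $V_1$ and $V_2$ of $P_1$ and $P_2$.

All $\lambda_i$-orbits have period at least $T_{\min}-o(1)$. For large $i$, Theorem 3 therefore gives a chain from $K$ to a single Hopf orbit $H_i$, and its $d\lambda_i$-area tends to zero. By the previous paragraphs, $H_i\subset V_1$ for large $i$. By (W), the whole chain projects into $V_1\cup V_2$ for large $i$.

If $K\subset P_2$, the components lying over $V_2$ form a chain from $K$ to $\emptyset$. Its area tends to $T_{\min}>0$, a contradiction. Hence $K$ is a Hopf orbit. By [Hr1, Theorem 1.7], it bounds a disk-like global surface of section. ∎
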